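\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{\scshape Theorem}
\newtheorem{proposition}[theorem]{\scshape Proposition}
\newtheorem{lemma}[theorem]{\scshape Lemma}
\theoremstyle{definition}
\newtheorem{remark}{\scshape Remark}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\jump}[1]{[\![#1]\!]}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title{Dust bodies with a sharp boundary in general relativity,\\ and Oppenheimer--Snyder collapse without symmetry}
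\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} {\small We study the Einstein--dust equations for compact bodies whose density jumps to zero at the surface. Without symmetry or smallness assumptions, we prove local existence and uniqueness in wave coordinates when the metric is $H^3$ on each side of the surface. The data are subject to two explicit junction conditions, which are also necessary in this class. We then show that the Oppenheimer--Snyder solution is stable under all such perturbations up to any time before its singularity. In particular, nearby non-spherical, inhomogeneous and rotating bodies form trapped surfaces.}

\tableofcontents

\section{Introduction}
\subsection{The Einstein--dust equations}
The model of black hole formation due to Oppenheimer \& Snyder \cite{OS} is a ball of dust whose density drops from a positive constant to zero at its surface. Local existence for dust goes back to Four\`es-Bruhat \cite{FB}, and Choquet-Bruhat \& Friedrich \cite{CBF} allowed the density to have compact support. Both require the density to be regular everywhere, so they do not apply to the Oppenheimer--Snyder data, or to any perturbation which keeps the jump.

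The initial value problem for bodies with a free surface is listed as open in Rendall's survey \cite[\S2.6]{Re}. For data satisfying compatibility conditions, it has since been solved for elastic solids by Andersson, Oliynyk \& Schmidt \cite{AOS}, and for liquids by Miao \& Shahshahani \cite{MS} and Hao, Huo \& Miao \cite{HHM}. Those proofs use the wave equation which elasticity or pressure provides for the matter. Dust has no such equation, and we know of no existence theorem for a dust body with a sharp boundary outside of symmetry.

The unknowns are a Lorentzian metric $g$, a density $\rho\ge0$, and a future unit timelike field $u$. They satisfy, in the sense of distributions,
\begin{equation}\label{ED}
\operatorname{Ric}(g)=8\pi\rho\,(u^\flat\otimes u^\flat+\tfrac12g)\,,\qquad \rho\nabla_uu=0\,,\qquad \operatorname{div}(\rho u)=0\,.
\end{equation}

\subsection{The initial value problem for a dust body}\label{ivp}
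Let $B\subset\R^3$ be a ball centered at $0$, and let $\Omega^+\Subset B$ be an open set with smooth boundary $\Gamma$. It may have several components. We write $\Omega^-$ for the complement of $\overline{\Omega^+}$, and $\jump f=f^+-f^-$ on $\Gamma$. The data are a Riemannian metric $h$, a second fundamental form $K=-\frac12\mathcal L_ng$, a density $\rho\ge0$ vanishing in $\Omega^-$, and a velocity $\xi$ with $|\xi|_h<1$ on $\overline{\Omega^+}$. Here $n$ is the future unit normal of the slice, and $u=W(n+\xi)$ with $W=(1-|\xi|_h^2)^{-1/2}$. We assume that
\begin{equation}\label{reg}
h\in H^2(B)\cap H^3(\Omega^\pm)\,,\quad K\in H^1(B)\cap H^2(\Omega^\pm)\,,\quad \rho\in H^2(\Omega^+)\,,\quad \xi\in H^3(\Omega^+)\,,
\end{equation}
and that the constraint equations hold:
\begin{equation}\label{con}
\operatorname{Scal}(h)-|K|^2+(\operatorname{tr}K)^2=16\pi\rho W^2\,,\qquad \operatorname{div}K-d\operatorname{tr}K=8\pi\rho W^2\xi^\flat\,.
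\end{equation}

Let $\nu$ be the outward $h$-unit normal of $\Gamma$, and set $\xi_\nu=h(\xi,\nu)$. Along $\Gamma$ we define
\[
\bb=-\frac{16\pi\rho^+}{1-\xi_\nu^2}\,\big(u^\flat\otimes u^\flat+\tfrac12g\big)\,,
\]
which is known from the data, since $g=(-1)\oplus h$ on $\R n\oplus TB$. The \emph{junction conditions} are
\begin{subequations}\label{J}
\begin{align}
\jump{\p_\nu^2h}(X,X')&=\bb(X,X') &&\text{for $X,X'$ tangent to }\Gamma\,,\label{J1}\\
2\jump{\p_\nu K}(X,X')&=\xi_\nu\bb(X,X')+\nu^\flat(X)\,\bb(n,X')+\nu^\flat(X')\,\bb(n,X) &&\text{for all }X,X'\in TB\,,\label{J2}
\end{align}
\end{subequations}
where $\p_\nu^2=\nu^i\nu^j\p_i\p_j$. They are invariant under piecewise smooth $C^2$ changes of coordinates. For a body released from rest, they reduce to $\jump{\p_\nu^2h}=-8\pi\rho^+h$ on $T\Gamma$. We call data satisfying \eqref{reg}--\eqref{J} \emph{admissible}.

\subsection{The Oppenheimer--Snyder solution}
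The Oppenheimer--Snyder data are $\bar h=\bar\phi^4\delta$, $K=0$, $\xi=0$, with constant density $\bar\rho$ on a ball $\Omega^+$. Here $\Delta\bar\phi=-2\pi\bar\rho\,\bar\phi^5{\bf1}_{\Omega^+}$ and $\bar\phi\to1$ at infinity. We take the area radius $r_0$ of $\Gamma$ to be larger than twice the mass $\mathsf M$, and increasing across $\Gamma$.

The development $\bar g$ is a Friedmann interior matched to a Schwarzschild exterior along a timelike cylinder $\Sigma$. Let $\tau$ be proper time along the geodesics normal to the initial slice. These geodesics foliate the region $|\tau|<\tau_s=\pi(r_0^3/8\mathsf M)^{1/2}$, and the ball collapses to a singularity at $\tau=\tau_s$. The initial slice contains no trapped surface. Before the time $\tau_s$, the surface of the ball crosses $r=2\mathsf M$, and trapped spheres appear outside it.

\subsection{Statement of the main results}
We use truncated cones $\cD=\{(t,y): 0\le t\le T,\ |y|\le R-ct\}$.

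\begin{theorem}[Existence and regularity for dust bodies]\label{thm1}
Let the data be admissible, and let $\Omega^+\Subset B_R\Subset B$. There are $T,c>0$ and a solution of \eqref{ED} on $\cD$, in wave coordinates, which induces the data on $B_R$ up to a diffeomorphism supported in $\overline{\Omega^+}$. The metric is $C^1$. The dust is confined to a region $\Omega^+(t)$ which moves with the flow and is bounded by an embedded surface of class $H^{5/2}$. With $\Omega^-(t)$ the rest of the time slice, and uniformly in $t\in[0,T]$,
\[
g\in H^3(\Omega^\pm(t))\,,\quad \p_tg\in H^2(\Omega^\pm(t))\,,\quad u\in H^3(\Omega^+(t))\,,\quad \rho\in H^2(\Omega^+(t))\,.
\]
Once the initial values of $g$ and $\p_tg$ in wave coordinates are fixed, the solution is unique in the larger class described in Proposition \ref{uniq}.
\end{theorem}

\begin{remark}
The conditions \eqref{J} are necessary for a solution of this regularity in wave coordinates; see Section \ref{sec3}. Part of them follows from \eqref{con}. What remains is a condition on the slicing (the $\nu\nu$ component of \eqref{J2}) and the trace-free tangential parts, which forbid the surface from radiating a curvature discontinuity. No higher-order compatibility condition is imposed. We do not treat data which violate \eqref{J}.
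\end{remark}

\begin{remark}
Proposition \ref{examples} provides admissible data for bodies of any number and shape, which may rotate. For comparison, the elastic theory of \cite{AOS} works with piecewise $H^4$ metrics and a hierarchy of compatibility conditions, and the construction of non-stationary data is deferred there.
\end{remark}

\begin{theorem}[Stability of Oppenheimer--Snyder collapse]\label{thm2}
Let $\mathcal Z$ be a compact subset of the region $0\le\tau<\tau_s$ of the Oppenheimer--Snyder spacetime. There are coordinates, a cone $\cD\supset\mathcal Z$, a ball $B$, and constants $\delta_0,C>0$ with the following property. If admissible data on $B$ satisfy
\[
\delta:=\sum_\pm\Big(\|h-\bar h\|_{H^3(\Omega^\pm)}+\|K\|_{H^2(\Omega^\pm)}\Big)+\|\rho-\bar\rho\|_{H^2(\Omega^+)}+\|\xi\|_{H^3(\Omega^+)}\le\delta_0\,,
\]
then they have a development on all of $\cD$, with the regularity stated in Theorem \ref{thm1}, and $\|g-\bar g\|_{C^1(\cD)}\le C\delta$. In particular, all admissible data close enough to the Oppenheimer--Snyder data develop a closed trapped surface.
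\end{theorem}

\begin{remark}
Changes of shape are included, by pulling the data back to the ball. Nothing is claimed at $\tau=\tau_s$, where inhomogeneous dust can form naked singularities \cite{Ch}. A stability result of this kind in spherical symmetry, for collisionless matter, is due to Andr\'easson \& Rein \cite{AR}.
\end{remark}

The obstacle to both theorems is a loss of derivatives. If $g$ is piecewise $H^3$, the geodesic equation gives only $u\in H^2$, hence $\rho\in H^1$, whereas the wave equation for $g$ needs $\rho\in H^2$. For regular densities, elliptic estimates recover the missing derivative; see Had\v zi\'c \& Speck \cite{HS}. Here, however, the source jumps across a moving surface, as the vorticity does in a vortex patch.

We therefore use the method of Coutand \& Shkoller \cite{CS}. They obtain the regularity of the velocity on both sides of a vortex patch from a two-phase elliptic problem with Sobolev coefficients in Lagrangian variables, and close the argument with Schauder's theorem. Our main observation is that the \emph{time integral of $\p g$ along the world lines}, which is what drives the velocity, solves a problem of the same kind. It is thus one derivative smoother than $\p g$ on both sides of the surface. From \cite{AO,AOS} we take the device of pulling back the metric components as scalars and treating their equation as a transmission problem.

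\medskip\noindent{\bf Notation.} Greek indices refer to spacetime coordinates $z=(t,y)$, and $a,b\in\{0,\dots,3\}$ to Lagrangian coordinates $(t,x)$. The indices $i,j$ are spatial. We write $\nabla$ for the spatial gradient of a function and $\p$ for its full gradient.

We regard $B$ as a subset of a large torus $\T^3$, and from now on $\Omega^-=\T^3\setminus\overline{\Omega^+}$. Let $\cH^l=H^l(\Omega^+)\times H^l(\Omega^-)$, with norm $\|\cdot\|_l$. Let $\cK^0=L^2(\T^3)$ and $\cK^l=\cH^l\cap H^1(\T^3)$ for $l\ge1$. We set
\[
\tn{f(t)}_l=\sum_{j=0}^l\|\p_t^jf(t)\|_{l-j}\,,\qquad X^l=\{f:\tn f_l\in L^\infty(0,T)\}\,,\qquad \cX=\{f\in X^3:\jump f=0\}\,.
\]
Bounds on these norms hold for almost every $t$. The product and chain rules of Appendix \ref{app} are used throughout.

\subsection{Outline of the paper}
Section \ref{sec2} writes the equations as a two-phase problem, and Section \ref{sec3} prepares the initial data. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{sec4} and \ref{sec5}. Both proofs rely on the linear theory of Section \ref{sec6}, which is independent of the earlier sections.

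\section{A two-phase problem for the metric}\label{sec2}
Given smooth functions $H_\beta(z)$, define
\[
C_\beta=g^{\lambda\mu}\big(\p_\lambda g_{\mu\beta}-\tfrac12\p_\beta g_{\lambda\mu}\big)-H_\beta\,.
\]
Wave coordinates are those with $C=0$ and $H=0$. The reduced equations are obtained from \eqref{ED} by replacing $\operatorname{Ric}_{\alpha\beta}$ with $\operatorname{Ric}_{\alpha\beta}-\nabla_{(\alpha}C_{\beta)}$. Let $U=(1,w)$ be proportional to $u$, and let $m=|\det g|^{1/2}\rho u^0$. The reduced equations then take the form
\begin{subequations}\label{red}
\begin{align}
\p_\lambda(g^{\lambda\mu}\p_\mu g)&=Q(z,g,\p g)+m\,S(g,w)\,,\label{reda}\\
U^\mu\p_\mu w&=P(g,w)\,\p g+\Theta(z)\,,\label{redb}\\
\p_\mu(mU^\mu)&=0\,,\label{redc}
\end{align}
\end{subequations}
with $mS=-16\pi\rho(u^\flat\otimes u^\flat+\frac12g)$. The functions $Q,S,P$ are smooth as long as $(g,w)$ belongs to
\[
\cO=\{g\text{ Lorentzian},\ g^{00}<0,\ g(U,U)<0\}\,.
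\]
For $\Theta=0$, equation \eqref{redb} is the geodesic equation with parameter $t$. We solve it on all of $\T^3$, so the exterior is filled with test particles. For use in Section \ref{sec5}, we allow $Q$ and $\Theta$ to be arbitrary smooth functions.

\emph{Reduced data} are initial values
\[
\mathbf d=(g,\p_tg,w,m)|_{t=0}=(g_0,g_1,w_0,m_0)\in(\cH^3\cap H^2(\T^3))\times\cK^2\times\cK^3\times\cH^2\,,
\]
with $(g_0,w_0)\in\cO$ and $m_0=0$ in $\Omega^-$. In each phase, \eqref{reda} determines $\p_t^2g(0)\in\cH^1$. We call $\mathbf d$ \emph{compatible} if
\begin{equation}\label{comp}
U^\lambda\jump{\p_\lambda\p_\mu g}=0\quad\text{on }\Gamma\text{ at }t=0\,.
\end{equation}

Let $\eta$ be the flow of $w$, and set $\Phi(t,x)=(t,\eta(t,x))$, $G=g\circ\Phi$ and $v=w\circ\Phi$. Define
\begin{equation}\label{defs}
A=(\p\Phi)^{-1}\,,\quad J=\det\nabla\eta\,,\quad Y_\mu=A^a_\mu\p_aG\,,\quad \gamma^{ab}=JA^a_\lambda A^b_\mu G^{\lambda\mu}\,,\quad L=\p_a(\gamma^{ab}\p_b\,\cdot\,)\,.
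\end{equation}
Then $Y=\p g\circ\Phi$ and $m\circ\Phi=m_0/J$, and \eqref{red} becomes
\begin{subequations}\label{lag}
\begin{align}
LG&=F:=JQ(\Phi,G,Y)+m_0S(G,v)\,,\label{laga}\\
\p_tv&=P(G,v)Y+\Theta(\Phi)\,,\qquad \eta=x+\textstyle\int_0^tv\,ds\,.\label{lagb}
\end{align}
\end{subequations}
Equation \eqref{laga} holds in distributions on $(0,T)\times\T^3$. With $N$ the Euclidean normal of $\Gamma$, it therefore contains the condition that the flux
\begin{equation}\label{flux}
N_i\gamma^{ib}\p_bG=\mathfrak m_\lambda G^{\lambda\mu}Y_\mu\,,\qquad \mathfrak m_\lambda=JA^i_\lambda N_i\,,
\end{equation}
has no jump. The covector $\mathfrak m$ is conormal to $\Phi([0,T]\times\Gamma)$. By the cofactor formula it involves only derivatives of $\Phi$ tangent to $[0,T]\times\Gamma$, so $\jump{\mathfrak m}=0$.

The covectors $A^i$ annihilate the timelike vector $(1,v)$, so their nonzero combinations are spacelike. Thus, while $(G,v)$ stays in a compact subset of $\cO$ and $\Phi$ is uniformly bi-Lipschitz, there is $c_0>0$ with
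\begin{equation}\label{ell}
\gamma^{00}\le-c_0\,,\qquad \gamma^{ij}\zeta_i\zeta_j\ge c_0|\zeta|^2\,.
\end{equation}

\section{The initial data}\label{sec3}
The covector $\nn=\nu^\flat+\xi_\nu n^\flat$ annihilates $T\Gamma$ and $u$, and $g^{-1}(\nn,\nn)=1-\xi_\nu^2$. If $\p g$ is continuous across the world tube of $\Gamma$, then the jump of $\p^2g$ is a multiple of $\nn\otimes\nn$. Equation \eqref{reda} then forces Lichnerowicz's relation \cite{Li}
\begin{equation}\label{Lich}
\jump{\p_\lambda\p_\mu g}=\nn_\lambda\nn_\mu\,\bb\,.
\end{equation}
Since
\begin{equation}\label{K}
K_{ij}=\tfrac12n^\mu(\p_ig_{\mu j}+\p_jg_{\mu i}-\p_\mu g_{ij})
\end{equation}
and $\nn(n)=-\xi_\nu$, this implies \eqref{J}. We now prove a converse.

\begin{lemma}\label{data}
Let $(h,K,\rho,\xi)$ be given on $\T^3$ and satisfy \eqref{reg} and \eqref{J}, with $\xi$ extended to an element of $\cK^3$ with $|\xi|_h<1$. Complete $h$ to a Lorentzian matrix $g_0$ by any choice of $g_{0\alpha}\in\cH^3\cap H^2(\T^3)$. After a change of coordinates and a change of $g_{0\alpha}$, both supported in $\overline{\Omega^+}$, these data induce compatible reduced data with $C=0$ at $t=0$.
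\end{lemma}
\begin{proof}
We first arrange that $\jump{\p_\nu^2g_0}=\bb$ in all components. By \eqref{J1}, the spatial part of the defect $\bb-\jump{\p_\nu^2g_0}\in H^{1/2}(\Gamma)$ has the form $N\otimes e+e\otimes N$. The trace theorem gives $\psi\in H^4(\Omega^+)$ with $\psi=\p_N\psi=\p_N^2\psi=0$ on $\Gamma$ and with any prescribed $\p_N^3\psi\in H^{1/2}(\Gamma)$. Extend $\psi$ by zero. If necessary, cut it off close to $\Gamma$, so that $\mathrm{id}+\psi$ is a diffeomorphism.

Pulling back by $\mathrm{id}+\psi$ preserves \eqref{reg}, the values of the data on $\Gamma$, and $\jump{\p_\nu K}$. It adds $N\otimes(h\p_N^3\psi)+(h\p_N^3\psi)\otimes N$ to $\jump{\p_N^2h}$. A suitable $\psi$ therefore removes the spatial defect. In the same way, we remove the defect in $g_{0\alpha}$ by adding a uniformly small function in $H^3(\Omega^+)$ which vanishes to first order on $\Gamma$.

Now \eqref{K} determines $\p_tg_{ij}$ and, as usual, $C=0$ determines $\p_tg_{0\alpha}$. Both belong to $\cK^2$. The fields $\rho$ and $\xi$ determine $m_0$ and $w_0$. Consider
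\[
d_{\lambda\mu}=\jump{\p_\lambda\p_\mu g}-\nn_\lambda\nn_\mu\bb\,,
\]
a symmetric bilinear form whose values are symmetric tensors. It vanishes if either argument is tangent to $\Gamma$, because $\jump{\p g}=0$. We have arranged that $d(\nu,\nu)=0$. The jump of \eqref{reda} gives $g^{\lambda\mu}d_{\lambda\mu}=0$, so $d(n,n)=0$.

It remains to consider $\mathsf c=d(\nu,n)$. By \eqref{K} and \eqref{J2}, $\mathsf c$ vanishes on pairs of spatial vectors. In the identity $\jump{\p_\nu C}=0$, the term $\nn\otimes\nn\otimes\bb$ does not contribute, because $\bb-\frac12g\operatorname{tr}\bb$ is a multiple of $u^\flat\otimes u^\flat$ and $\nn(u)=0$. What is left is $\mathsf c(n,\cdot)=\frac12n^\flat\operatorname{tr}\mathsf c$. Since $\operatorname{tr}\mathsf c=-\mathsf c(n,n)$, we get $\mathsf c=0$. Thus \eqref{Lich} holds, and \eqref{comp} follows from $\nn(U)=0$.
\end{proof}

The following examples are of Bowen--York type \cite{BY}.

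\begin{proposition}\label{examples}
Let $\Omega^+\subset\R^3$ be any smooth bounded open set. Let $\sigma\in H^3(\Omega^+)$, and let $\mathsf j\in H^3(\Omega^+)\cap H^1_0(\Omega^+)$ be a vector field with $|\mathsf j|<\sigma$ on $\overline{\Omega^+}$. There are asymptotically flat admissible data with conformally flat metric $\phi^4\delta$, energy density $\phi^{-5}\sigma$ and momentum density $\phi^{-10}\mathsf j$.

Suppose that $\Omega^+$ is the image of the Oppenheimer--Snyder ball under a smooth diffeomorphism $\chi$, supported in a fixed ball and $C^4$-close to the identity, and that $(\sigma,\mathsf j)\circ\chi$ is $H^3$-close to $(\bar\rho\bar\phi^5,0)$. Then the data pulled back by $\chi$ satisfy the hypothesis of Theorem \ref{thm2}.
\end{proposition}
\begin{proof}
Extend $\sigma$ and $\mathsf j$ by zero. Use the fundamental solution to solve $\operatorname{div}\mathsf A=8\pi\mathsf j$ with $\mathsf A=\nabla X+\nabla X^T-\frac23(\operatorname{div}X)\delta$. Since $\mathsf j\in H^1(\R^3)$, we have $\mathsf A\in H^2_{\rm loc}(\R^3)$ and $\mathsf A=O(|x|^{-2})$. The equation
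\[
\Delta\phi=-2\pi\sigma-\tfrac18|\mathsf A|^2\phi^{-7}
\]
has a solution between the subsolution $\phi_0=1+\frac12|x|^{-1}*\sigma$ and the supersolution $\phi_0+\frac1{32\pi}|x|^{-1}*|\mathsf A|^2$. It is locally $W^{2,p}$ for all $p<\infty$, and piecewise $H^3$ by Lemma \ref{elliptic} applied with cut-offs. Set
\[
h=\phi^4\delta\,,\quad K=\phi^{-2}\mathsf A\,,\quad \xi=\phi^{-5}\mathsf j/\sigma\,,\quad \rho=\phi^{-5}\sigma(1-|\xi|_h^2)\,.
\]
Then \eqref{reg} and \eqref{con} hold, and $|\xi|_h<1$ because $\phi\ge1$. On $\Gamma$ we have $\xi=0$ and $\jump{\p_\nu K}=0$, which gives \eqref{J2}. Moreover $\jump{\p_N^2\phi}=-2\pi\sigma$, so $\jump{\p_\nu^2h}=-8\pi\rho h$, which gives \eqref{J1}.

In the perturbative case, $\mathsf A$ is small, and the two barriers show that $\phi\circ\chi-\bar\phi$ is uniformly small. Lemma \ref{elliptic}, applied to the equation for this difference, makes it locally small in $\cH^3$.
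\end{proof}

\section{Existence and regularity for dust bodies: Proof of Theorem \ref{thm1}}\label{sec4}
Extend $h$, $K$ and $\xi$ to $\T^3$ by cutting off, without changing $h$ and $K$ on $B_R$. Lemma \ref{data}, with $H=0$, gives compatible reduced data $\mathbf d$ which satisfy the constraints on $B_R$. We first solve \eqref{lag} for arbitrary compatible data.

\subsection{The functional framework}\label{frame}
Differentiating \eqref{lag} formally in each phase determines the initial values $G_j,v_j\in\cH^{3-j}$ of $\p_t^jG$ and $\p_t^jv$ for $j\le2$. They are locally Lipschitz functions of $\mathbf d$. We have $Y(0)\in\cK^2$, and \eqref{comp} says that $\p_tY(0)\in\cK^1$. From $\p_tG=Y_0+v^iY_i$ and \eqref{lagb}, it follows that
\begin{equation}\label{jets}
G_j,\,v_j\in\cK^{3-j}\qquad(j=0,1,2)\,.
\end{equation}
It also follows that the flux \eqref{flux} and its first time derivative have no jump at $t=0$.

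Let $\cC$ be the set of pairs $(G,v)\in\cX$ with these initial derivatives and with $\tn{(G,v)}_3\le M$ on $[0,T]$. For large $M$, it is nonempty by Lemma \ref{ext}. It is convex, and compact in $C([0,T];L^2)$. Below, $C_0$ denotes constants which depend on the data but not on $M$, and $T\le1$ is small depending on $M$.

\subsection{The fixed-point procedure}\label{fix}
\step{Step 1. The coefficients.} Given $(G,v)\in\cC$, let $\eta=x+\int_0^tv\,ds$. Define $A,J,Y,\gamma,L,F$ by \eqref{defs} and \eqref{laga}, and write $P=P(G,v)$. Since $v$ is Lipschitz on $\T^3$, for small $T$ the map $\Phi$ is bi-Lipschitz, $(G,v)$ stays in a fixed compact subset of $\cO$, and \eqref{ell} holds.

The functions $\gamma$ and $A$ depend smoothly on $(G,v,\nabla\eta)$. This triple and its time derivative $(\p_tG,\p_tv,\nabla v)$ are bounded in $X^2$. Hence
\begin{equation}\label{coef}
\tn{\p_t\gamma}_2+\tn F_2+\tn P_3\le C(M)\,,\qquad \tn\gamma_2+\tn A_2+\tn P_2\le C_0+TC(M)\le 2C_0\,.
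\end{equation}

\step{Step 2. The new metric.} We solve $L\tilde G=F$ with initial values $G_0,G_1$. The compatibility conditions of Proposition \ref{wave} involve only $\gamma(0)$, $\p_t\gamma(0)$ and $F(0)$. These agree with their formal values, so the conditions hold by Section \ref{frame}, and $\p_t^2\tilde G(0)=G_2$. The quantity $D_0$ in that proposition is at most $C_0$. We obtain $\tilde G\in\cX$ with
\[
\tn{\tilde G}_3^2\le e^{C(M)T}\big(C_0+TC(M)\big)\,.
\]
For small $T$, the functions $\tilde G$ and $\tilde Y_\mu=A^a_\mu\p_a\tilde G$ therefore satisfy $\tn{\tilde G}_3+\tn{\tilde Y}_2\le C_0$.

\step{Step 3. The time integral of $\tilde Y$ gains a derivative.} Since $\jump{\tilde G}=0$ and $\jump\Phi=0$, the jump $\jump{\tilde Y}$ annihilates the tangent space of $\Phi([0,T]\times\Gamma)$. It is thus a multiple of $\mathfrak m$. The flux $\mathfrak m_\lambda G^{\lambda\mu}\tilde Y_\mu$ has no jump, and $\mathfrak m$ is spacelike, so $\jump{\tilde Y}=0$.

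Consequently $\tilde g=\tilde G\circ\Phi^{-1}$ is $H^2$ in spacetime. With the Lipschitz metric $g=G\circ\Phi^{-1}$, it solves
\[
\p_\lambda(g^{\lambda\mu}\p_\mu\tilde g)=(F/J)\circ\Phi^{-1}\,.
\]
We apply $\p_\beta$ in the sense of distributions and pull back by $\Phi$, to find
\begin{equation}\label{Yeq}
L\tilde Y_\beta=\p_af^a_\beta\,,\qquad f^a_\beta=A^a_\beta F+JA^a_\lambda\,(G^{-1}Y_\beta G^{-1})^{\lambda\mu}\,\tilde Y_\mu\,.
\end{equation}
The discontinuous source now appears under a divergence, and $\tn f_2\le C(M)$. Proposition \ref{gain} shows that $Z=\int_0^t\tilde Y\,ds$ belongs to $L^\infty(0,T;\cK^3)$, with $\|Z\|_3\le C_0$ for small $T$.

\step{Step 4. The new velocity.} Define
\[
\tilde v=v_0+\int_0^t\big(P\tilde Y+\Theta(\Phi)\big)\,ds\,.
\]
Then $\jump{\tilde v}=0$, $\tn{\p_t\tilde v}_2\le C_0$, and $\tilde v$ has the initial derivatives $v_0,v_1,v_2$. In each phase,
\[
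\nabla\int_0^tP\tilde Y\,ds=P\,\nabla Z+\int_0^t\big(\nabla P\,\tilde Y-\p_tP\,\nabla Z\big)\,ds\,.
\]
Since $\cH^2$ is an algebra,
\begin{equation}\label{vel}
\Big\|\int_0^tP\tilde Y\,ds\Big\|_3\le C\|P(t)\|_2\|Z(t)\|_3+C\int_0^t\tn P_3\big(\|\tilde Y\|_2+\|Z\|_3\big)\,ds\,.
\end{equation}
Thus $\tn{\tilde v}_3\le C_0+TC(M)$, and the lost derivative has been recovered.

\step{Step 5. The fixed point.} Choosing $M$ large and then $T$ small, we see that $(G,v)\mapsto(\tilde G,\tilde v)$ maps $\cC$ into itself. Suppose that a sequence in $\cC$ converges in $C([0,T];L^2)$. By interpolation, the corresponding $\gamma,A,P,F,\Phi$ converge uniformly. Any weak-$*$ limit of the images then solves the limiting linear equations, whose solution is unique. So the map is continuous, and Schauder's theorem gives a fixed point.

At the fixed point, $Y=\tilde Y\in X^2$ has no jump. The functions $g=G\circ\Phi^{-1}$, $w=v\circ\Phi^{-1}$ and $m=(m_0/J)\circ\Phi^{-1}$ solve \eqref{red}. Moreover $g\in C^1$, $\p^2g\in L^\infty_tL^6_y$, and $w$ is Lipschitz. The bi-Lipschitz map $\eta(t)$ is $H^3$ on $\Omega^\pm$, so composition with its inverse preserves piecewise $H^2$ regularity. Applying this to $Y$, $(\nabla v)(\nabla\eta)^{-1}$ and $m_0/J$ gives the regularity in Theorem \ref{thm1}, with $\Omega^+(t)=\eta(t,\Omega^+)$. The trace theorem shows that $\eta(t,\Gamma)$ is of class $H^{5/2}$.

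\subsection{The fixed point solves the Einstein--dust equations}\label{gauge}
Choose $c$ so that the lateral boundary of $\cD$ is spacelike. Decrease $T$ so that this boundary does not meet the body. By \eqref{redb} and \eqref{redc}, the tensor $\rho\,u\otimes u$ is divergence free in distributions. The contracted Bianchi identity holds for $g\in C^1\cap H^2$, as one sees by mollifying $g$. The reduced equations therefore give
\[
\nabla^\alpha\big(\nabla_\alpha C_\beta+\nabla_\beta C_\alpha-g_{\alpha\beta}\nabla^\mu C_\mu\big)=0\,.
\]
In coordinates, this reads
\[
\p_\lambda(g^{\lambda\mu}\p_\mu C)=e_1\,\p C+e_0\,C\,,\qquad e_1\in L^\infty\,,\quad e_0\in L^\infty_tL^6_y\,.
\]
Since $C\circ\Phi\in X^2$ has no jump, $C$ and $\p C$ belong to $C([0,T];L^2)$. On $B_R$ we have $C(0)=0$. The Gauss--Codazzi equations and \eqref{con}, used in each phase, give $\p_tC(0)=0$ there in the usual way.

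The $L^2$ norm of the right-hand side is controlled by the energy of $C$. The energy inequality on $\cD$ holds for $H^1$ solutions by Friedrichs' lemma, because $g$ is Lipschitz. Hence $C=0$ on $\cD$, and \eqref{ED} holds.

\subsection{Uniqueness}
Two solutions may jump across different surfaces. We therefore compare their densities in $H^{-1}$, in the spirit of Loeper \cite{Lo}.

\begin{proposition}\label{uniq}
Let $(g,w,m)$ and $(g',w',m')$ solve \eqref{red} on a cone $\cD$ with spacelike lateral boundary. Assume for each solution that $(g,w)$ is Lipschitz with values in a compact subset of $\cO$, that $\p^2g\in L^\infty_tL^3_y$, and that $m\ge0$ is bounded and vanishes near the lateral boundary. If $g=g'$, $\p_tg=\p_tg'$, $m=m'$ and $mw=m'w'$ at $t=0$, then the same equalities hold on $\cD$.
\end{proposition}
\begin{proof}
Let hats denote differences. With norms taken over the sections of $\cD$, set
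\[
\cE(t)=\|\hat g\|_{H^1}+\|\p_t\hat g\|_{L^2}+\|\sqrt{m'}\,\hat w\|_{L^2}\,.
\]
By \eqref{redb}, $|U'^\mu\p_\mu\hat w|\le C(|\hat w|+|\hat g|+|\p\hat g|)$. Together with \eqref{redc} for $m'$, this gives
\[
\|\sqrt{m'}\,\hat w(t)\|_{L^2}^2\le C\int_0^t\cE^2\,ds\,.
\]
Next, \eqref{redc} shows that for Lipschitz $\varphi$,
\begin{equation}\label{dual}
\int\hat m\,\varphi\,dy\,\Big|_t=\int_0^t\!\!\int\big(\hat m\,U^\mu\p_\mu\varphi+m'\hat w\cdot\nabla\varphi\big)\,dy\,ds\,.
\end{equation}
Transport by a Lipschitz extension of $w$ is bounded on $H^1(\R^3)$. Taking $U^\mu\p_\mu\varphi=0$ therefore gives $\|\hat m(t)\|_{H^{-1}}\le C\int_0^t\cE\,ds$.

Finally, with $S=S(g,w)$,
\[
\p_\lambda(g^{\lambda\mu}\p_\mu\hat g)=r+\hat mS\,,\qquad \|r\|_{L^2}\le C\cE\,,
\]
where we used $\|\hat g\,\p^2g'\|_{L^2}\le\|\hat g\|_{L^6}\|\p^2g'\|_{L^3}$. The energy identity with the timelike multiplier $U^\mu\p_\mu\hat g$ yields
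\[
\|\p\hat g(t)\|_{L^2}^2\le C\int_0^t\cE^2\,ds+C\,\Big|\int_0^t\!\!\int\hat m\,S\cdot U^\mu\p_\mu\hat g\,dy\,ds\Big|\,.
\]
Let $\varphi=S\cdot\hat g$. The last integrand equals $\hat m\,U^\mu\p_\mu\varphi-\hat m\,(U^\mu\p_\mu S)\cdot\hat g$. We integrate the first term by \eqref{dual}, noting that $\|\varphi\|_{H^1}\le C\cE$. For the second, \eqref{redb} shows that $U^\mu\p_\mu S$ is bounded in $L^\infty\cap W^{1,3}$, so it is a multiplier of $H^1$. The integral is thus at most
\[
C\,\cE(t)\int_0^t\cE\,ds+C\int_0^t\cE^2\,ds\,.
\]
It follows that $\cE(t)^2\le C\int_0^t\cE^2\,ds$. Hence $\cE=0$, and then $\hat m=0$.
\end{proof}

In particular, $g$, $\rho$ and $\rho u$ do not depend on the choice of exterior test particles. Theorem \ref{thm1} is proved.

\section{Stability of Oppenheimer--Snyder collapse: Proof of Theorem \ref{thm2}}\label{sec5}
\step{Step 1. Coordinates for the background.} Work in a slab $|\tau|\le\tau_1<\tau_s$ which contains $\mathcal Z$ in its interior. The first and second fundamental forms of $\Sigma$ agree from the two sides. Hence, in Gaussian coordinates about $\Sigma$, the metric $\bar g$ is $C^1$ and is smooth up to $\Sigma$ on each side. We use the smooth structure they define, and let $s$ be the signed distance to $\Sigma$.

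The function $\tau$ differs from the Gaussian time coordinate by $O(s^2)$. Patching the two in a thin collar gives a smooth time function $t$. In the same collar we smooth the comoving radial label, keeping it increasing and constant on $\Sigma$. This produces coordinates $z=(t,y)$ in which $\Sigma$ is the cylinder over $\Gamma$ and time reflection is $t\mapsto-t$.

We make one more change, so that the gauge source becomes smooth. Since $\Sigma$ is non-characteristic, on each side there are unique formal power series $z'^\mu=z^\mu+O(s^2)$ with $\Box_{\bar g}z'^\mu=0$. Their $s^2$ coefficients agree, because $\bar g$ is $C^1$. Sum them by Borel's lemma, respecting time reflection, and cut off $z'-z$ in a thin collar. Then $z'$ is a piecewise smooth $C^2$ coordinate system, $C^1$-close to $z$, with the same initial slice and the same cylinder $\Sigma$.

We rename these coordinates $z$. In them $\bar g$ is still $C^1$ and piecewise smooth, and its contracted Christoffel symbols vanish to infinite order on $\Sigma$. The functions $H_\beta$ for which $\bar g$ satisfies $C=0$ are therefore smooth. On the initial slice, the new coordinates differ from the isotropic ones by a fixed piecewise smooth $C^2$ diffeomorphism. This preserves admissibility and changes $\delta$ by a bounded factor.

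Fix $T$ with $\mathcal Z\subset\{0\le t\le T\}$. The coordinate speed of light is bounded on this slab. Choose $c$ larger than this bound. Then choose $R$ so that $\cD$ contains $\mathcal Z$ and the body, both away from its lateral boundary. Let $\bar w$ be the velocity of the geodesics normal to the initial slice; it is continuous and piecewise smooth.

Outside $B_{R+1}$, interpolate the lapse, shift and spatial metric of $\bar g$ to their Minkowski values, and interpolate $\bar w$ to zero among timelike directions. Pass to a large torus, and define $H$ there by $C=0$. The resulting errors in \eqref{reda} and \eqref{redb} are smooth functions of $z$ which vanish on $\cD$. We absorb them into $Q$ and $\Theta$. We now have a piecewise smooth solution $(\bar G,\bar v)$ of \eqref{lag} on $[0,T]\times\T^3$, with compatible data $\bar{\mathbf d}$.

\step{Step 2. The perturbed data.} Let $B$ contain $B_{R+2}$ in the new coordinates. Glue $h$ and $K$ to the background outside $B_{R+1}$, and add an extension of $\xi$ to the background velocity. Apply Lemma \ref{data}, starting from the background values of $g_{0\alpha}$.

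The background satisfies \eqref{Lich}, so the defect in that lemma is $O(\delta)$ in $H^{1/2}(\Gamma)$. Using fixed right inverses of the trace maps, the corrections are $O(\delta)$ in $H^4(\Omega^+)$ and $H^3(\Omega^+)$ respectively, and no further cut-off is needed. Since the background is piecewise smooth, we obtain compatible data with $\|\mathbf d-\bar{\mathbf d}\|\le C\delta$.

\step{Step 3. A fixed point on the whole interval.} Let hats denote differences from the background. For constants $C_*,k\ge1$ to be chosen, set
\[
\varepsilon(t)=C_*\delta e^{kt}\,,\qquad I(t)=\delta+\Big(\int_0^t\varepsilon^2\,ds\Big)^{1/2}\le\delta+k^{-1/2}\varepsilon(t)\,.
\]
Let $\cC$ now consist of the pairs $(G,v)\in\cX$ with the initial derivatives \eqref{jets} and with $\tn{(\hat G,\hat v)(t)}_3\le\varepsilon(t)$. It is nonempty for large $C_*$, by Lemma \ref{ext} applied to the differences of the initial derivatives.

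We shall take $\delta_0$ so small that $\varepsilon(T)$ lies below a threshold fixed by the background. Then $\Phi$ is bi-Lipschitz, \eqref{ell} holds, and the map $(G,v)\mapsto(\tilde G,\tilde v)$ of Section \ref{fix} is defined on $[0,T]$. The constants $C$ below depend only on the background and on $T$. As in \eqref{coef},
\[
\tn{\p_t\hat\gamma}_2+\tn{\hat Y}_2+\tn{\hat F}_2+\tn{\hat P}_3\le C\varepsilon(t)\,,\qquad \tn{\hat\gamma}_2+\tn{\hat A}_2+\tn{\hat P}_2+\tn{\hat\eta}_3\le CI(t)\,.
\]
The difference $\tilde G-\bar G$ solves
\[
L(\tilde G-\bar G)=\hat F-\p_t(\hat\gamma^{0b}\p_b\bar G)-\p_i(\hat\gamma^{ib}\p_b\bar G)\,.
\]
No derivative is lost, because $\bar G$ is piecewise smooth. Proposition \ref{wave}, in which $D_0\le C\delta$, gives $\tn{\tilde G-\bar G}_3\le CI$. Hence $\tn{\tilde Y-\bar Y}_2\le CI$.

Both $\tilde Y$ and $\bar Y$ have no jump, and by \eqref{Yeq},
\[
L(\tilde Y-\bar Y)=\p_a\big(f^a-\bar f^a-\hat\gamma^{ab}\p_b\bar Y\big)\,.
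\]
The expression in parentheses is at most $C(\varepsilon+I)$ in the norm $\tn\cdot_2$. Proposition \ref{gain} gives $\|\int_0^t(\tilde Y-\bar Y)\,ds\|_3\le CI$. Finally,
\[
\p_t(\tilde v-\bar v)=P(\tilde Y-\bar Y)+\hat P\bar Y+\Theta(\Phi)-\Theta(\bar\Phi)\,,
\]
and this is at most $CI$ in $\tn\cdot_2$. To bound its time integral in $\cH^3$, we use \eqref{vel} for the first term and estimate the others directly. Altogether,
\[
\tn{(\tilde G-\bar G,\tilde v-\bar v)(t)}_3\le CI(t)\le C\delta+Ck^{-1/2}\varepsilon(t)\,.
\]
With $C_*\ge2C$ and $k\ge4C^2$, the right-hand side is at most $\varepsilon(t)$. As before, Schauder's theorem gives a fixed point.

\step{Step 4. Conclusion.} At the fixed point, $\hat G$, $\hat Y$ and $\hat\eta$ are $O(\delta)$ uniformly. Since $\bar g$ and $\p\bar g$ are Lipschitz, $\|g-\bar g\|_{C^1}\le C\delta$. For small $\delta$, the lateral boundary of $\cD$ is still spacelike and disjoint from the body. Section \ref{gauge} then shows that \eqref{ED} holds on $\cD$.

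Now take $\mathcal Z$ to be a trapped sphere in the vacuum region of the background. The null expansions of a fixed surface depend continuously on the metric in $C^1$. Thus $\mathcal Z$ is trapped for $g$ when $\delta$ is small. \qed

\section{Regularity for linear two-phase problems}\label{sec6}
\subsection{The elliptic problem}
The next lemma is the two-phase estimate of \cite[\S6]{CS}. We recall the argument, since our $\Omega^+$ need not be diffeomorphic to a ball.

\begin{lemma}\label{elliptic}
Let $\mathsf a\in\cH^2$ be a symmetric matrix with $\mathsf a\ge c_0>0$, and let $l\in\{1,2\}$. Suppose that $\psi\in H^1(\T^3)$ solves $\p_i(\mathsf a^{ij}\p_j\psi)=\p_ip^i+q$ in distributions, with $p\in\cH^l$ and $q\in\cH^{l-1}$. Then $\psi\in\cK^{l+1}$, and
\[
\|\psi\|_{l+1}\le C(c_0,\|\mathsf a\|_2)\,\big(\|p\|_l+\|q\|_{l-1}+\|\psi\|_0\big)\,.
\]
\end{lemma}
\begin{proof}
Subtract $\psi$ from both sides, and approximate $\mathsf a$, $p$ and $q-\psi$ by piecewise smooth functions. The approximate solutions are piecewise smooth by the classical theory, and converge to $\psi$ in $H^1$. So it suffices to prove the estimate for piecewise smooth functions.

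Flatten $\Gamma$ in a chart, and take a cut-off $\chi$. Testing with $\chi\p_{\rm tan}^{2l}(\chi\psi)$, which has no jump, controls $\p_{\rm tan}^l\nabla(\chi\psi)$ in $L^2$. The remaining derivatives follow in each phase by solving the equation for $\mathsf a^{33}\p_3^2\psi$. Away from $\Gamma$, all directions are treated as tangential. The commutators are bounded by
\[
\|\nabla\mathsf a\|_{L^6}\|\nabla^l\psi\|_{L^3}+(l-1)\|\nabla^2\mathsf a\|_{L^2}\|\nabla\psi\|_{L^\infty}\le C\|\mathsf a\|_2\|\psi\|_{l+3/4}\,,
\]
and the cut-off errors by $C\|\mathsf a\|_2\|\psi\|_l$. Interpolation between $\cH^0$ and $\cH^{l+1}$ absorbs both.
\end{proof}

\subsection{The wave equation}
In the rest of this section, $\gamma$ is any symmetric matrix satisfying \eqref{ell} with $\gamma,\p_t\gamma\in X^2$, and $L=\p_a(\gamma^{ab}\p_b\,\cdot\,)$. Constants $C_1$ depend on $c_0$, on $\sup_t\tn\gamma_2$, and on an upper bound for $T$. Constants $C_2$ may also depend on $\sup_t\tn{\p_t\gamma}_2$.

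We consider
\begin{equation}\label{lin}
L\psi=F+\p_if^i\,,\qquad (\psi,\p_t\psi)(0)=(\psi_0,\psi_1)\in\cK^3\times\cK^2\,,
\end{equation}
with $F,f,\p_tf\in X^2$. In each phase, the equation determines the formal derivatives $\psi_2\in\cH^1$ and $\psi_3\in L^2$ at $t=0$. The \emph{compatibility conditions} are that $\psi_2$, the flux $N_i(\gamma^{ib}\p_b\psi-f^i)$, and the time derivative of this flux have no jump at $t=0$. We follow the familiar scheme of estimating time derivatives first \cite{Ko,AO}.

\begin{proposition}\label{wave}
Under the compatibility conditions, \eqref{lin} has a unique solution $\psi\in\cX$. It satisfies $\p_t^2\psi(0)=\psi_2$ and
\begin{equation}\label{west}
\tn{\psi(t)}_3^2\le e^{C_2t}\Big(C_1D_0^2+C_2\int_0^t\big(\tn F_2^2+\tn{\p_tf}_2^2\big)\,ds\Big)\,,
\end{equation}
where $D_0=\sum_{j=0}^3\|\psi_j\|_{3-j}+\tn{F(0)}_1+\tn{f(0)}_2$.
\end{proposition}
\begin{proof}
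\step{Step 1. Finite-energy solutions.} Consider $L\zeta=F'+\p_if'^i$ with $F',f',\p_tf'\in L^2_tL^2_x$ and data in $H^1\times L^2$. When we test with $\p_t\zeta$, the two terms containing $\gamma^{0i}\,\p_i\p_t\zeta\,\p_t\zeta$ cancel. Hence
\[
\frac d{dt}\int\Big(-\tfrac12\gamma^{00}|\p_t\zeta|^2+\tfrac12\gamma^{ij}\p_i\zeta\,\p_j\zeta-f'^i\p_i\zeta\Big)dx\le C_2\big(\|\p\zeta\|_0^2+\|F'\|_0^2+\|\p_tf'\|_0^2\big)\,.
\]
No spatial derivative of $\gamma$ occurs. Galerkin's method gives a solution with
\begin{equation}\label{en}
\|\p\zeta(t)\|_0^2\le e^{C_2t}\Big(C_1\big(\|\p\zeta(0)\|_0^2+\|f'(0)\|_0^2\big)+C_2\int_0^t\big(\|F'\|_0^2+\|\p_tf'\|_0^2\big)\,ds\Big)\,.
\end{equation}
The equation shows that $\p\zeta$ is weakly continuous in $L^2$.

For uniqueness, extend a solution with zero data and sources by zero to $t<0$, and mollify in time. Since $\gamma$ is Lipschitz in $t$, the commutators of the mollifier with $\gamma^{ab}$, applied to $\p_b\zeta$, tend to zero in $H^1_tL^2_x$ by Friedrichs' lemma. The energy computation applies to the mollified solution, and gives $\zeta=0$ in the limit.

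\step{Step 2. Existence when $\p_t^j\gamma$ is bounded for $j\le3$.} Set
\[
\cR_1^a=\p_t\gamma^{ab}\,\p_b\psi\,,\qquad \cR_2^a=\p_t\gamma^{ab}\,\p_b\p_t\psi\,.
\]
The equation for $\zeta=\p_t^2\psi$ is
\begin{equation}\label{zeta}
L\zeta=\p_t^2F+\p_i\p_t^2f^i-\p_a\big(\p_t\cR_1^a+\cR_2^a\big)\,.
\end{equation}
We regard it as an equation for $\zeta$ with data $(\psi_2,\psi_3)$, where $\psi=\psi_0+t\psi_1+\int_0^t(t-s)\zeta\,ds$. The functions $\p_t\cR_1+\cR_2$ and their time derivatives are controlled in $L^2$ by the data and the energy of $\zeta$ up to time $t$. By \eqref{en}, Picard iteration converges.

The residual of \eqref{lin} then has vanishing second time derivative. By compatibility, it vanishes at $t=0$ together with its first time derivative. So $\psi$ solves \eqref{lin}. That equation and its time derivative can be written as
\begin{align}
\p_i(\gamma^{ij}\p_j\psi)&=\p_i\big(f^i-\gamma^{i0}\p_t\psi\big)+F-\cR_1^0-\gamma^{0b}\p_b\p_t\psi\,,\label{e0}\\
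\p_i(\gamma^{ij}\p_j\p_t\psi)&=\p_i\big(\p_tf^i-\cR_1^i-\gamma^{i0}\zeta\big)+\p_tF-\p_t\cR_1^0-\cR_2^0-\gamma^{0b}\p_b\zeta\,.\label{e1}
\end{align}
We apply Lemma \ref{elliptic} three times. First \eqref{e0} gives $\psi\in\cK^2$, then \eqref{e1} gives $\p_t\psi\in\cK^2$, and then \eqref{e0} gives $\psi\in\cK^3$. Thus $\psi\in\cX$.

\step{Step 3. The estimate.} By the product rule \eqref{prod},
\[
\tn{\cR_1}_2+\tn{\cR_2}_1\le C_2\tn\psi_3\,,\qquad \tn{\cR_1(0)}_1+\|\cR_2(0)\|_0\le C_1D_0\,.
\]
Integrating in time, we find that
\begin{equation}\label{low}
\tn{\cR_1}_1+\|\cR_2\|_0+\tn F_1+\tn f_2+\tn\psi_2\le C_1D_0+C_2\int_0^t\big(\tn\psi_3+\tn F_2+\tn{\p_tf}_2\big)\,ds\,.
\end{equation}
Lemma \ref{elliptic}, applied to \eqref{e1} and then to \eqref{e0}, bounds $\tn\psi_3$ by $C_1$ times the sum of $\|\p\zeta\|_0$ and the left-hand side of \eqref{low}. Applying \eqref{en} to \eqref{zeta} gives
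\[
\|\p\zeta(t)\|_0^2\le e^{C_2t}\Big(C_1D_0^2+C_2\int_0^t\big(\tn\psi_3^2+\tn F_2^2+\tn{\p_tf}_2^2\big)\,ds\Big)\,.
\]
Gronwall's inequality now yields \eqref{west}.

\step{Step 4. General coefficients.} Let $\mathsf S_\epsilon$ act in each phase by extension, mollification in $x$, and restriction. Set
\[
\gamma_\epsilon=\mathsf S_\epsilon\gamma+(1-\mathsf S_\epsilon)\big(\gamma(0)+t\,\p_t\gamma(0)\big)\,.
\]
Since $\gamma(0),\p_t\gamma(0)\in\cH^2\subset L^\infty$, Step 2 applies to $\gamma_\epsilon$. Moreover $\gamma_\epsilon$ and $\p_t\gamma_\epsilon$ equal $\gamma$ and $\p_t\gamma$ at $t=0$. Thus $\psi_2$ and the compatibility conditions are unchanged, while $\psi_3$ changes by at most $C_1D_0$ in $L^2$.

As $\epsilon\to0$, the second term of $\gamma_\epsilon$ and its time derivative tend to zero in $\cH^2$, and $\gamma_\epsilon\to\gamma$ uniformly. The constants in \eqref{west} are therefore uniform for small $\epsilon$. A weak-$*$ limit of the solutions proves the proposition.
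\end{proof}

\subsection{The gain of one derivative}
\begin{proposition}\label{gain}
Let $Y\in X^2$ have no jump and satisfy $LY=\p_af^a$ in distributions, with $f\in X^2$. Then $Z=\int_0^tY\,ds$ belongs to $L^\infty(0,T;\cK^3)$, and
\[
\|Z(t)\|_3\le e^{C_2t}\Big(C_1\sup_{s\le t}\tn{Y(s)}_2+C_2\int_0^t\tn f_2\,ds\Big)\,.
\]
\end{proposition}
\begin{proof}
Integrate the equation over $(0,t)$, and integrate by parts in time. This gives the two-phase elliptic problem
\begin{equation}\label{Zeq}
\p_i(\gamma^{ij}\p_jZ)=\p_i\Big(p^i+\int_0^t\p_t\gamma^{ij}\,\p_jZ\,ds\Big)+q\,,
\end{equation}
where
\[
p^i=\int_0^t\big(f^i+\p_t\gamma^{i0}\,Y\big)\,ds-\big[\gamma^{i0}Y\big]_0^t\,,\qquad q=\big[f^0-\gamma^{0b}\p_bY\big]_0^t\,.
\]
These satisfy
\[
\|p\|_2+\|q\|_1\le(C_1+C_2t)\sup_{s\le t}\tn Y_2+C\int_0^t\tn f_2\,ds\,.
\]
For a given $Z'$, let $\mathcal TZ'$ be the solution of
\[
\p_i(\gamma^{ij}\p_j\mathcal TZ')-\mathcal TZ'=\p_i\Big(p^i+\int_0^t\p_t\gamma^{ij}\,\p_jZ'\,ds\Big)+q-Z\,.
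\]
With the weight $e^{-kt}$ and $k$ large, $\mathcal T$ is a contraction on $L^\infty(0,T;H^1)$, by the Lax--Milgram estimate. Its fixed point there is $Z$. Since $\p_t\gamma$ is bounded in the algebra $\cH^2$, Lemma \ref{elliptic} shows that $\mathcal T$ is also a contraction on $L^\infty(0,T;\cK^3)$. The two fixed points coincide, so $Z\in L^\infty(0,T;\cK^3)$. Lemma \ref{elliptic} applied to \eqref{Zeq}, followed by Gronwall's inequality, gives the estimate.
\end{proof}

\appendix
\section{Products and extensions}\label{app}
In three dimensions, multiplication maps $H^i\times H^j$ into $H^l$ whenever $i,j\ge l\ge0$ and $i+j-l\ge2$. By Leibniz's rule,
\begin{equation}\label{prod}
\tn{ff'}_l\le C\tn f_2\tn{f'}_l\quad(l\le2)\,,\qquad \tn{ff'}_3\le C\tn f_3\tn{f'}_3\,,\qquad \|ff'\|_0\le C\|f\|_1\|f'\|_1\,.
\end{equation}
With the chain rule, it follows that composition with a smooth function is bounded and Lipschitz for the norms $\tn\cdot_2$ and $\tn\cdot_3$, on bounded sets of functions with values in a compact subset of its domain. We also use
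\[
\tn{f(t)}_l\le\tn{f(0)}_l+\int_0^t\tn{\p_tf}_l\,ds\,,\qquad \tn{\p_tf}_l\le\tn f_{l+1}\,.
\]

\begin{lemma}\label{ext}
Given $f_j\in\cK^{3-j}$ for $j=0,1,2$, there is $f\in\cX$ with $\p_t^jf(0)=f_j$ and $\tn f_3\le C\sum_j\|f_j\|_{3-j}$.
\end{lemma}
\begin{proof}
Let $E$ be an extension operator from $\Omega^-$ which is bounded on $H^l$ for $0\le l\le3$. The map $f\mapsto(f^-,\,f^+-Ef^-)$ identifies $\cK^0$ with $L^2(\Omega^-)\times L^2(\Omega^+)$. For $l\ge1$, it identifies $\cK^l$ with $H^l(\Omega^-)\times(H^l\cap H^1_0)(\Omega^+)$. By Grisvard's theorem \cite{Gr},
\[
[L^2,H^3\cap H^1_0]_{l/3}=H^l\cap H_0^1\qquad(l=1,2)\,.
\]
Hence there is a self-adjoint operator $\Lambda\ge1$ on $L^2$ with $D(\Lambda^l)=\cK^l$ for $0\le l\le3$. Take $\chi\in C_c^\infty(\R)$ equal to $1$ near $0$, and set $f=\sum_j\frac{t^j}{j!}\chi(t\Lambda)f_j$. The bound follows from the spectral theorem, since $\kappa^{3-l}|\p_t^l(t^j\chi(t\kappa))|\le C\kappa^{3-j}$ for $\kappa\ge1$.
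\end{proof}

\end{document}
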